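\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\gb}{\bar g}
\newcommand{\Hb}{\bar H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,d}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks[2]

\title[Global rigidity and quasi-local mass in the three-sphere]{Global
Scalar-Curvature Rigidity and Quasi-Local Mass in the Three-Sphere}
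\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\mathbb S^3$ be a convex domain whose boundary has
principal curvatures at least $\cot(\pi/8)$, for example a geodesic ball of
radius at most $\pi/8$. We prove that a compact orientable three-manifold
with $R\geq6$, with the same boundary metric as $\Omega$ and no smaller
boundary mean curvature, is isometric to $\Omega$. Nothing is assumed about
its topology or its distance from the round metric. This locates the global
rigidity radius of three-dimensional caps within a factor of four.

When the principal curvatures are at least $50$, we also prove the
Shi--Tam inequality with positive cosmological constant: the Brown--York mass
of every mean-convex fill-in with $R\geq6$, weighted by the static potential
of the sphere, is nonnegative and vanishes only for $\Omega$. Both results
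follow from a level-set identity for a semilinear Dirichlet problem. The
positive mass theorem is not used.
\end{abstract}
\maketitle

\section{Introduction}
A lower bound for scalar curvature limits how mean convex the boundary of a
compact manifold can be. For Euclidean and hyperbolic models, sharp forms of
this principle follow from the positive mass theorem \cite{shitam,shitamhyp}.
The spherical model behaves differently. Brendle, Marques, and Neves
\cite{bmn} found counterexamples to Min-Oo's conjecture on the hemisphere, so
a spherical positive mass theorem must restrict the size of the domain.
For metrics near the round one, Brendle and Marques \cite{bm} and Cox, Miao,
and Tam \cite{cmt} obtained explicit ranges of rigid caps. Gong and Wei
\cite{gongwei} recently completed this local theory by treating every cap
smaller than the hemisphere.

Let $\gb$ be the unit round metric on $\Sph^3$. By a \emph{convex domain} we
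mean a compact geodesically convex domain $\Omega$ in an open hemisphere, with
smooth boundary $\Sigma$. Its outward mean curvature is denoted by $\Hb$. A
\emph{fill-in} of $\Sigma$ is a smooth compact connected orientable Riemannian
three-manifold $(M,g)$ together with an isometry $\partial M\to\Sigma$. We
write $H$ for the outward mean curvature of $\partial M$, regarded as a
function on $\Sigma$. The global problem asks whether
\begin{equation}\label{eq:admissible}
R(g)\geq6\quad\hbox{in }M,\qquad H\geq\Hb\quad\hbox{on }\Sigma
\end{equation}
determines the fill-in. Following \cite{gongwei}, let $r_{\mathrm{glob}}(3)$
be the supremum of the radii up to which this is true for geodesic balls.

The examples of \cite{bmn} give $r_{\mathrm{glob}}(3)<\pi/2$. Zhang and Zhao
\cite{zhangzhao} proved that the global radius is positive in every dimension.
They view a small cap as a perturbation of a Euclidean ball and use
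quantitative stability estimates for the positive mass theorem. The constant
recorded in their paper, which was not optimized, corresponds to a radius
below $2^{-576}$ in dimension three. Our first result reaches domains whose
size is comparable to that of the hemisphere.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\Sph^3$ be a convex domain whose boundary has principal
curvatures at least $\cot(\pi/8)=1+\sqrt2$. Every fill-in satisfying
\eqref{eq:admissible} is isometric to $\Omega$, by an isometry extending the
given identification of the boundaries. In particular,
\[
\frac\pi8\leq r_{\mathrm{glob}}(3)<\frac\pi2.
\]
\end{theorem}

Min-Oo's conjecture was modeled on the equality case of the positive mass
theorem, and it is natural to look for the mass inequality behind
Theorem~\ref{thm:main}. The Euclidean inequality is that of Shi and Tam
\cite{shitam}, which compares total mean curvatures. On the sphere, the
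linearized problem shows that the mean curvature has to be weighted by a static
potential \cite{bm,gongwei}. Our second result is the corresponding nonlinear
inequality.

\begin{theorem}\label{thm:mass}
Let $\Omega\subset\Sph^3$ be a convex domain whose boundary has principal
curvatures at least $50$. Fix $o\in\Omega$ and put
$\lambda=\cos\dist(o,\cdot)$. Every fill-in with $R(g)\geq6$ and $H>0$
satisfies
\begin{equation}\label{eq:mass}
\int_\Sigma\lambda\,(\Hb-H)\dd A\geq0.
\end{equation}
Equality holds if and only if $(M,g)$ is isometric to $\Omega$ as a fill-in.
\end{theorem}

Up to the factor $8\pi$, the left side of \eqref{eq:mass} is the Brown--York
mass with de Sitter reference. We know of no earlier positivity theorem for it
that allows arbitrary fill-ins. Neither theorem requires the boundary to be
round, or even nearly round.

Apart from \cite{zhangzhao}, earlier global rigidity theorems for caps impose
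conditions in the interior. Hang and Wang \cite{hangwang} work in the round
conformal class, and Spiegel \cite{spiegel} assumes local conformal flatness.
Hu, Liu, and Shi \cite{hls} and Lee and Tam \cite{leetam} assume $g\geq\gb$.
In a different direction, Agostiniani, Borghini, and Mazzieri \cite{abm}
define mass-type invariants for positive cosmological constant by potential
theory.

\begin{remark}
We do not determine $r_{\mathrm{glob}}(3)$, and we do not expect the constants
$\pi/8$ and $50$ to be optimal. The proofs use the Gauss--Bonnet theorem on
level sets and are confined to dimension three.
\end{remark}

The argument belongs to the level-set method of Stern \cite{stern}, as
developed in \cite{bkks,hkk,amo}. Choose a pole outside $\Omega$ and let
$\rho$ be the distance from it. The function $\bar w=\sin\rho$ solves
\begin{equation}\label{eq:model}
\Delta w=\frac{2\abs{\nabla w}^2}{w}-w,
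\end{equation}
and $\abs{\nabla\bar w}=\cos\rho$ is a static potential. For solutions of
\eqref{eq:model} on any three-manifold, Stern's formula can be completed to
an identity involving only $R-6$, a sum of squares, and the Gauss curvature of
the level sets. No volume term is left over. We solve a Dirichlet problem on
the fill-in with the boundary values of $\bar w$, and subtract the identity on
$\Omega$. Taking Dirichlet data from a reference domain in this way is an idea
used by Alaee, Khuri, and Yau \cite{aky} with Minkowski reference.

The remaining boundary term depends on the unknown normal derivative of $w$.
As with the boost angle of Wang and Yau \cite{wangyau}, one would like the
worst case to be the model value. For \eqref{eq:model} this is false: the
boundary term is unbounded above. Moreover, solutions can have interior
maxima, which destroy the control of the level sets. The key observation is
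that the equation can be altered for both large and small values of
$\abs{\nabla\log w}$ without losing the sign in the interior. Both difficulties
then disappear. For a ball of radius at most $\pi/8$ and a fill-in with
$R(g)\geq6$ and $H>24/5$, the outcome is
\begin{equation}\label{eq:intro-round}
\int_\Sigma(H-\Hb)\dd A\leq\frac14\int_\Sigma\frac{(H-\Hb)^2}{H-24/5}\dd A.
\end{equation}

To pass from \eqref{eq:intro-round} to \eqref{eq:mass}, we attach collars of
scalar curvature $6$, using the construction of Bartnik \cite{bartnik} and
Shi--Tam. In the Euclidean case such collars can be continued to infinity.
Here they must stop at a finite radius. We show that the mass lost along a
collar of definite length already exceeds the quadratic error in
\eqref{eq:intro-round}.

Section~\ref{sec:prelim} fixes the pole and simplifies the topology of the
fill-in. Section~\ref{sec:identity} introduces the modified equation and its
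integral identity. Section~\ref{sec:boundary} estimates the boundary term.
Theorems~\ref{thm:main} and \ref{thm:mass} are proved in
Sections~\ref{sec:rigidity} and \ref{sec:mass}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Geometry and conventions}
We regard $\Sph^3$ as the unit sphere of $\R^4$. The outward unit normal of a
boundary is $\nu$, and its second fundamental form is $\II=\nabla\nu$. Thus a
geodesic ball $B(r)$ has $\Hb=2\cot r$. The Laplacian is the trace of the
Hessian. We include a short proof of the spherical form of Blaschke's rolling
theorem.

\begin{lemma}\label{lem:rolling}
Suppose the principal curvatures of a convex domain $\Omega$ are at least
$\cot\delta$, where $0<\delta<\pi/2$. For each $x\in\Sigma$, the closed ball
of radius $\delta$ with center $\cos\delta\,x-\sin\delta\,\nu(x)$ contains
$\Omega$.
\end{lemma}
\begin{proof}
Fix $q\in\Omega$ and $\delta<\delta'<\pi/2$, and consider
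$f(x)=\ip{\cos\delta'\,x-\sin\delta'\,\nu(x)}{q}$ on $\Sigma$. Its gradient is
$(\cos\delta'-\sin\delta'\,\II)q^T$, where $q^T$ is the component of $q$
tangent to $\Sigma$. The first factor is negative definite. At a minimum point
we therefore have $q=\cos t\,x-\sin t\,\nu$, with $0\leq t<\pi$ by convexity.
There
\[
0\leq\Hess f=(\cos\delta'-\sin\delta'\,\II)(\sin t\,\II-\cos t).
\]
Hence $t\leq\delta$ and $\min f=\cos(\delta'-t)\geq\cos\delta'$. Let
$\delta'\downarrow\delta$.
\end{proof}

\subsection{The position of the pole}
Until the end of Section~\ref{sec:rigidity}, $\Omega$ satisfies the hypothesis
of Theorem~\ref{thm:main}. By Lemma~\ref{lem:rolling}, its diameter is at most
$\pi/4$. A \emph{pole} for $\Omega$ is a point $P\in\Sph^3$ such that
$\rho=\dist(P,\cdot)$ satisfies
\[
\max_\Omega\rho=\frac{5\pi}{12}.
\]
Poles exist by continuity. Fix one, and define $\theta\in[0,\pi]$ on $\Sigma$
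by $\cos\theta=\partial_\nu\rho$.

\begin{lemma}\label{lem:pole}
The function $\rho|_\Sigma$ has exactly two critical points, both
nondegenerate. Moreover,
\begin{equation}\label{eq:pole}
2-\sqrt3\leq\cot\rho\leq\sqrt3\quad\hbox{in }\Omega,\qquad
\cot\rho\cos\theta\leq\frac13\quad\hbox{on }\Sigma.
\end{equation}
\end{lemma}
\begin{proof}
The diameter bound gives $\pi/6\leq\rho\leq5\pi/12$, which is the first
inequality. At a critical point of $\rho|_\Sigma$ we have $\nu=\pm\nabla\rho$,
and the Hessian is $\cot\rho\mp\II$. This is definite because
$\sqrt3<1+\sqrt2$. A Morse function without saddles on a two-sphere has exactly
two critical points.

Put $\delta=\pi/8$. The ball in Lemma~\ref{lem:rolling} contains a point with
$\rho=5\pi/12$, so its center is at distance at least $7\pi/24$ from $P$. That
is,
\[
\cos\delta\cos\rho+\sin\delta\sin\rho\cos\theta\leq\cos\frac{7\pi}{24}<0.61.
\]
If $\cot\rho\cos\theta\geq1/3$, the left side is at least
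\[
\Bigl(\cos\delta-\frac{\sin\delta}3\Bigr)\cos\rho+\frac{\sin\delta}{3\cos\rho}
\geq\frac23\sqrt{\sin\delta\,(3\cos\delta-\sin\delta)}
=\frac13\sqrt{4\sqrt2-2}>0.63,
\]
a contradiction.
\end{proof}

\subsection{Reduction of the topology}
We use \cite[Lemma~4.1]{hi}, which rests on the work of Meeks, Simon, and Yau
and involves no curvature condition. In a complete asymptotically flat
three-manifold, remove the closure of the union of all compact immersed minimal
surfaces. The metric completion of the component containing a given end is then
diffeomorphic to $\R^3$ minus finitely many open balls with disjoint closures,
and its boundary is minimal. The same reduction is used in \cite{bkks}.

\begin{lemma}\label{lem:topology}
Let $(M,g)$ be a fill-in with $H>0$. There is a compact simply connected
Riemannian manifold $N$ whose interior is an open subset of $M$, and whose
boundary consists of $\Sigma$ and a finite union $\Sigma'$ of minimal spheres.
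If $\Sigma'$ is empty, then $N=M$.
\end{lemma}
\begin{proof}
Extend $g$ smoothly across $\Sigma$ by a metric $dt^2+\gamma_t$ on
$[0,\infty)\times\Sigma$. Since $H>0$, we can make every slice strictly mean
convex and the metric Euclidean near infinity. Indeed, one first deforms
$\gamma_t$ to a round metric while multiplying it by a rapidly increasing
function of $t$, and then continues with an increasing warping function. By
the maximum principle, compact minimal surfaces avoid the added end and a
neighborhood of $\Sigma$. Apply the result just quoted and remove the end.
\end{proof}

\section{The level-set identity}\label{sec:identity}
Equation \eqref{eq:model} can be written as
$\Delta w=w(\Gamma+\frac12s\Gamma')$, where $s=\abs{\nabla w}/w$ and
$\Gamma(s)=s^2-1$. By \eqref{eq:pole}, the model solution only sees the
values $2-\sqrt3\leq s\leq\sqrt3$. We change $\Gamma$ outside this interval.

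\subsection{The profile}
Let $0<\varepsilon<1/100$ be an absolute constant, to be fixed in
Lemma~\ref{lem:slope}. Choose a smooth function $\chi:[0,\infty)\to[0,1]$ that
is a multiple of $s^2$ near zero, equals one for $s\geq\varepsilon$, and
satisfies
\[
0\leq s\chi'\leq\min\{2\chi,1\}.
\]
These inequalities are invariant under dilations of $s$, so $\chi$ exists for
every $\varepsilon$. Choose also a smooth function $k$ with $0\leq k'\leq1$,
equal to $s$ for $s\leq\sqrt3$ and constant for $s\geq\sqrt3+\varepsilon$.
Define
\begin{equation}\label{eq:profile}
\Gamma(s)=2\int_0^sk(t)\dd t-\chi(s),\qquad
J(s)=3-\frac14(\Gamma')^2+\frac{\Gamma\Gamma'}s+\Gamma-s\Gamma'.
\end{equation}

\begin{lemma}\label{lem:profile}
We have $J\geq0$ on $(0,\infty)$ and $J=0$ on $[\varepsilon,\sqrt3]$. If
$J(s)=0$, then $\Gamma(s)=s^2-1$ and $\Gamma'(s)=2s$.
\end{lemma}
\begin{proof}
For $s\leq\sqrt3$ we have $\Gamma=s^2-\chi$, and
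\[
J=3(1-\chi)+s\chi'+\chi'\Bigl(\frac\chi s-\frac{\chi'}4\Bigr).
\]
Each term is nonnegative, and the sum vanishes exactly when $\chi=1$ and
$\chi'=0$.

For $s\geq\sqrt3$, put $d=s-k$, which is nonnegative and nondecreasing. Then
\begin{equation}\label{eq:large-s}
\Gamma=2ks-k^2-1-e,\qquad
0\leq e:=2\int_0^sk'(t)\,d(t)\dd t\leq2\varepsilon\min\{d,\varepsilon\}.
\end{equation}
Since $d/s\geq\frac12\min\{d,\varepsilon\}$, substitution gives
\[
J=2(k^2+1)\frac ds-e\Bigl(1+\frac{2k}s\Bigr)
\geq(4-6\varepsilon)\min\{d,\varepsilon\}.
\]
This is positive unless $d=e=0$.
\end{proof}

\subsection{The Dirichlet problem}
Let $N$ be as in Lemma~\ref{lem:topology}. For a positive function $w$ on $N$,
write
\[
p=\abs{\nabla w},\qquad s=\frac pw,\qquad S_t=\{w=t\}.
\]

\begin{lemma}\label{lem:existence}
There is a smooth function $w$ on $N$, with values between the extreme values
of $\sin\rho$ on $\Sigma$, such that
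\begin{equation}\label{eq:pde}
\Delta w=w\Bigl(\Gamma(s)+\frac s2\Gamma'(s)\Bigr),\qquad
w=\sin\rho\ \hbox{ on }\Sigma,\qquad \partial_\nu w=0\ \hbox{ on }\Sigma'.
\end{equation}
If $t\in w(N)$ is a regular value of both $w$ and $w|_{\partial N}$, then $S_t$
is connected and has nonempty boundary.
\end{lemma}
\begin{proof}
The equation has the form $\Delta w=\ip{b(w,\nabla w)}{\nabla w}$, where
\[
b=\frac{\Gamma+\frac12s\Gamma'}{s^2}\,\frac{\nabla w}w.
\]
The function $\Gamma$ is a multiple of $s^2$ near zero and is affine near
infinity. Hence $b$ is a smooth bounded function of $w>0$ and $\nabla w$.

Consider the convex set of $v\in C^1(N)$ with values between the extreme values
of $\sin\rho|_\Sigma$. Assign to $v$ the solution of
$\Delta w=\ip{b(v,\nabla v)}{\nabla w}$ with the boundary conditions in
\eqref{eq:pde}. By the maximum principle and the $W^{2,4}$ estimate, this is a
continuous map of the set into a compact subset of itself. Schauder's theorem
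gives a fixed point, which is smooth by elliptic regularity.

By the strong maximum principle and the Hopf lemma on $\Sigma'$, each component
of $\{w<t\}$ or $\{w>t\}$ meets $\Sigma$. Each of these two sets intersects
$\Sigma$ in a disk, by Lemma~\ref{lem:pole}. Thus $N\setminus S_t$ has two
components. Every component of $S_t$ separates the simply connected manifold
$N$, so $S_t$ is connected. It contains the circle $\{w=t\}\cap\Sigma$.
\end{proof}

\subsection{A divergence formula}
Where $p>0$, put $\mathbf n=\nabla w/p$. Let $A_S$, $H_S$, $K_S$, and
$\nabla^S$ denote the second fundamental form, mean curvature, Gauss curvature,
and gradient of the level sets. Set
\begin{align}
X&=\nabla p-\frac12\Gamma'(s)\nabla w,\notag\\
D&=\frac{R-6}2+\frac12\abs{A_S^\circ}^2+\abs{\nabla^S\log p}^2
+\frac34\bigl(H_S-\Gamma'(s)\bigr)^2+J(s),\label{eq:D}
\end{align}
where $A_S^\circ$ is the trace-free part of $A_S$.

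\begin{lemma}\label{lem:divergence}
On $\{p>0\}$, a solution of \eqref{eq:pde} satisfies $\divg X=p\,(D-K_S)$.
\end{lemma}
\begin{proof}
Write $G(w,p)=w\Gamma(p/w)$, so that $G_p=\Gamma'$ and
$G_w=\Gamma-s\Gamma'$. The equation and the identity
$\Delta w=pH_S+\mathbf n(p)$ give
\begin{equation}\label{eq:X}
\mathbf n(p)=G+\frac p2G_p-pH_S,\qquad
X=\nabla p-(\Delta w)\mathbf n+G\mathbf n=\nabla^Sp+(G-pH_S)\mathbf n.
\end{equation}
The Bochner formula and the Gauss equation read
\begin{align*}
\Delta p&=p\abs{A_S}^2+p^{-1}\abs{\nabla^Sp}^2
+p\Ric(\mathbf n,\mathbf n)+\mathbf n(\Delta w),\\
2\Ric(\mathbf n,\mathbf n)&=R-2K_S+H_S^2-\abs{A_S}^2.
\end{align*}
Combining them as in \cite{stern}, we obtain
\[
\divg\bigl(\nabla p-(\Delta w)\mathbf n\bigr)
=p\Bigl(\frac R2-K_S+\frac12\abs{A_S^\circ}^2+\abs{\nabla^S\log p}^2\Bigr)
-\frac p4H_S^2-H_S\,\mathbf n(p).
\]
Add $\divg(G\mathbf n)=GH_S+pG_w+G_p\,\mathbf n(p)$. By \eqref{eq:X},
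\begin{align*}
-\frac p4H_S^2+(G_p-H_S)\,\mathbf n(p)+GH_S+pG_w
&=p\Bigl[\frac34(H_S-G_p)^2-\frac14G_p^2+\frac{GG_p}p+G_w\Bigr]\\
&=p\Bigl[\frac34(H_S-\Gamma')^2+J-3\Bigr].\qedhere
\end{align*}
\end{proof}

\subsection{Integration over the level sets}
Away from the critical points of $w|_{\partial N}$, define $\sigma\in\R$ by
\begin{equation}\label{eq:sigma}
\partial_\nu w=\abs{\nabla^\partial w}\sinh\sigma,\qquad
p=\abs{\nabla^\partial w}\cosh\sigma,
\end{equation}
where $\nabla^\partial$ is the gradient along $\partial N$.

\begin{proposition}\label{prop:integral}
If $R\geq6$, then
\begin{equation}\label{eq:integral}
\int_{\{p>0\}}pD\dd v\leq2\pi\osc_\Sigma w
+\int_\Sigma\bigl(-\sigma\Delta_\Sigma w-Hp+w\Gamma(s)\tanh\sigma\bigr)\dd A.
\end{equation}
For $N=\Omega$ and $w=\sin\rho$, both sides vanish.
\end{proposition}
\begin{proof}
\textit{Step 1: Critical points.}
For $\eta>0$, let $p_\eta=(p^2+\eta)^{1/2}$ and
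$X_\eta=\nabla p_\eta-\frac12\Gamma'\nabla w$. The Bochner formula gives
\[
p_\eta\Delta p_\eta\geq\Ric(\nabla w,\nabla w)+\ip{\nabla w}{\nabla\Delta w}.
\]
The field $\Gamma'\nabla w$ is $C^1$, and its derivative vanishes where $p=0$.
Thus $\divg X_\eta$ is bounded below independently of $\eta$ and is nonnegative
on $\{p=0\}$. The fields $X_\eta$ are uniformly bounded and vanish on
$\{p=0\}$. By Fatou's lemma and dominated convergence, $\divg X$ is integrable
on $\{p>0\}$ and
\begin{equation}\label{eq:fatou}
\int_{\{p>0\}}\divg X\dd v\leq\int_{\partial N\cap\{p>0\}}\ip X\nu\dd A.
\end{equation}
On $\partial N$, the sets $\{p>0\}$ and $\{\nabla^\partial w\ne0\}$ differ by
at most two points.

\textit{Step 2: The boundary flux.}
Where $\nabla^\partial w\ne0$, put
$\mathbf m=\nabla^\partial w/\abs{\nabla^\partial w}$ and write
\[
\mathbf n=\cos\phi\,\nu+\sin\phi\,\mathbf m,\qquad
\mathbf c=\sin\phi\,\nu-\cos\phi\,\mathbf m.
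\]
Then $\mathbf c$ is the outward conormal of the level set,
$\cos\phi=\tanh\sigma$, and $d\phi=-\sin\phi\,d\sigma$. Let $\mathbf t$ be a
unit tangent of $\partial S_t$, and let $\kappa$ be the geodesic curvature of
this curve in $S_t$. We compute $\ip{\nabla_{\mathbf m}\mathbf n}{\mathbf c}$
in two ways, using $\nabla_{\mathbf n}\mathbf n=\nabla^S\log p$, and we
differentiate $\nu=\cos\phi\,\mathbf n+\sin\phi\,\mathbf c$ along $\mathbf t$.
This gives
\begin{align*}
\sin\phi\,\mathbf c(\log p)-\cos\phi\,A_S(\mathbf c,\mathbf c)
&=-\mathbf m(\phi)-\II(\mathbf m,\mathbf m),\\
\cos\phi\,A_S(\mathbf t,\mathbf t)+\kappa\sin\phi&=\II(\mathbf t,\mathbf t).
\end{align*}
With the last expression for $X$ in \eqref{eq:X}, it follows that
\begin{equation}\label{eq:flux}
\ip X\nu-\kappa\abs{\nabla^\partial w}
=\ip{\nabla^\partial w}{\nabla^\partial\sigma}-Hp+w\Gamma(s)\tanh\sigma.
\end{equation}
Differentiating \eqref{eq:sigma} shows that
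$\abs{\nabla^\partial w}\abs{\nabla^\partial\sigma}$ is bounded. Hence every
term of \eqref{eq:flux} is bounded. On $\Sigma'$ the right side vanishes,
because $\sigma=0$ and $\Sigma'$ is minimal.

\textit{Step 3: Gauss--Bonnet.}
By Sard's theorem and Lemma~\ref{lem:existence}, $S_t$ has Euler characteristic
at most one for almost every $t\in w(N)$. For such $t$,
Lemma~\ref{lem:divergence} gives
\[
\int_{S_t}D\leq\int_{S_t}\frac{\divg X}p+2\pi-\int_{\partial S_t}\kappa.
\]
Integrate in $t$, and use the coarea formula on $N$ and on $\partial N$,
together with \eqref{eq:fatou} and \eqref{eq:flux}. At the two critical points
of $w|_\Sigma$, the function $\sigma$ is at worst logarithmically singular. We
may therefore integrate
$\ip{\nabla^\partial w}{\nabla^\partial\sigma}$ by parts on $\Sigma$. This
proves \eqref{eq:integral}.

On $\Omega$, the function $w=\sin\rho$ has $s=\cot\rho\in[\varepsilon,\sqrt3]$,
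solves \eqref{eq:pde}, and has $D=0$. It has no critical points. Its level sets
are connected subsets of two-spheres bounded by one circle, hence disks. Every
step above is then an equality.
\end{proof}

\section{The boundary inequality}\label{sec:boundary}
In the boundary integrand of \eqref{eq:integral}, only $H$ and $\sigma$ depend
on the fill-in. We show that, for $H=\Hb$, the integrand is largest at the
value of $\sigma$ taken by the model. Throughout,
\[
L=\frac{24}5<2+2\sqrt2\leq\Hb.
\]

\subsection{An estimate in one variable}
Fix a point of $\Sigma$ with $0<\theta<\pi$, and put
\[
c=\cot\rho,\qquad z=c\sin\theta=\frac{\abs{\nabla^\partial w}}w,\qquad
y_0=c\cos\theta.
\]
We use $y=z\sinh\sigma=\partial_\nu w/w$ as a variable, so that
$s=(y^2+z^2)^{1/2}=z\cosh\sigma$. The model corresponds to $y=y_0$, $s=c$, and
a value $\sigma_0$ of $\sigma$. Define
\[
j(y)=\frac{d}{d\sigma}\bigl(\Gamma(s)\tanh\sigma\bigr)
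=\Gamma'(s)\frac{y^2}s+\Gamma(s)\frac{z^2}{s^2}.
\]

\begin{lemma}\label{lem:slope}
If $\varepsilon$ is a sufficiently small absolute constant, then
\begin{equation}\label{eq:slope}
\frac{j(y)-j(y_0)}{y-y_0}\leq L\qquad\hbox{for all }y\ne y_0.
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1: The unmodified profile.}
For $\varepsilon\leq s\leq\sqrt3$, the function $j$ agrees with
\[
j_1(y)=2y^2+z^2-\frac{z^2}{s^2},\qquad\hbox{and}\qquad
\frac{j_1(y)-j_1(y_0)}{y-y_0}=(y+y_0)\Bigl(2+\frac{\sin^2\theta}{s^2}\Bigr).
\]
We have $(y+y_0)\sin\theta=y\sin\theta+z\cos\theta\leq s$ and
$(c^2+y^2)^{1/2}\sin\theta\leq s$. By \eqref{eq:pole}, the quotient is
therefore at most
\[
\frac23+2\abs y+\bigl((2-\sqrt3)^2+y^2\bigr)^{-1/2}.
\]
For $\abs y\leq1/5$, this is at most $\frac23+\frac25+2+\sqrt3<L$. It is convex
in $\abs y$ for $\abs y\geq1/5$, and at $\abs y=7/4$ it is less than
$\frac23+\frac72+\frac47<L$. Hence $j_1$ satisfies \eqref{eq:slope} for
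$\abs y\leq7/4$.

\textit{Step 2: Large gradients.}
Let $s>\sqrt3$. Then $\abs y>\abs{y_0}$, and
\[
j'(y)=\frac ys\Bigl[\Gamma'+\Gamma''\frac{y^2}s
+\frac{2z^2}{s^2}\Bigl(\Gamma'-\frac\Gamma s\Bigr)\Bigr],
\qquad \Gamma'-\frac\Gamma s=\frac{k^2+1+e}s,
\]
by \eqref{eq:large-s}. If $y<0$, then $j'\leq0$, and \eqref{eq:slope} extends
from $s=\sqrt3$ to larger $s$. If $y>0$ and $s\leq7/4$, then $j\leq j_1$,
because $\Gamma\leq s^2-1$ and $\Gamma'\leq2s$. Thus Step~1 applies. If $y>0$
and $s\geq7/4$, then $\Gamma''=0$, $\Gamma'\leq7/2$, and
$\Gamma'-\Gamma/s\leq5/2$. Consequently
\[
j'(y)\leq\max_{0\leq u\leq1}u\Bigl(\frac72+5(1-u^2)\Bigr)<4.3<L,
\]
and \eqref{eq:slope} extends from $s=7/4$ to larger $s$.

\textit{Step 3: Small gradients.}
Let $s<\varepsilon$. The bounds on $\chi$ give
\[
j(y)=2y^2+z^2-\frac{s\chi'y^2+\chi z^2}{s^2}\in[-1,2\varepsilon^2].
\]
Since $z<\varepsilon$, we also have $\abs{y_0}=c+O(\varepsilon)$ and
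$j(y_0)=2y_0^2+O(\varepsilon)$, with absolute constants. If $y_0<0$, the
quotient in \eqref{eq:slope} is negative. If $y_0>0$, it is at most
\[
2y_0+\frac1c+O(\varepsilon)\leq\frac23+2+\sqrt3+O(\varepsilon)<L.\qedhere
\]
\end{proof}

\subsection{Comparison with the round domain}
\begin{proposition}\label{prop:comparison}
Let $(M,g)$ be a fill-in with $R\geq6$ and $H>L$. Then
\begin{equation}\label{eq:comparison}
0\leq\int_{\{p>0\}}pD\dd v\leq\int_\Sigma\cos\rho
\Bigl[\Hb-H+(1-\sin\theta)\frac{(H-\Hb)^2}{H-L}\Bigr]\dd A.
\end{equation}
If $H\equiv\Hb$, then $p=\cos\rho$ on $\Sigma$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:profile} gives $D\geq0$. Computing on $\Omega$ with
$\bar w=\sin\rho$, we find
\[
\Delta_\Sigma w=\Delta\bar w-\Hess\bar w(\nu,\nu)-\Hb\,\partial_\nu\bar w
=w\bigl(2y_0^2+z^2-\sin^2\theta-\Hb y_0\bigr)=w\bigl(j(y_0)-\Hb y_0\bigr).
\]
Subtract from the boundary integrand in \eqref{eq:integral} its value on
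$\Omega$. Since $ds/d\sigma=y$, the difference is
\[
w\int_{\sigma_0}^\sigma\bigl[j(y)-j(y_0)-\Hb(y-y_0)\bigr]\dd\sigma
+(\Hb-H)ws.
\]
Put $\tau=\sigma-\sigma_0$. By Lemma~\ref{lem:slope}, the integral is at most
$-(\Hb-L)(s-c-y_0\tau)$. Now $wc=\cos\rho$ and
\[
\frac sc=\cosh\tau+\cos\theta\sinh\tau=:F(\tau).
\]
Proposition~\ref{prop:integral} therefore yields
\begin{equation}\label{eq:before-max}
\int_{\{p>0\}}pD\dd v\leq\int_\Sigma(\Hb-L)\cos\rho\,
\bigl[1+\tau\cos\theta-aF(\tau)\bigr]\dd A,\qquad a=\frac{H-L}{\Hb-L}>0.
\end{equation}
The bracket is strictly concave in $\tau$. When $a=1$, its maximum is zero and
is attained at $\tau=0$. This proves the last assertion.

In general, let $\Psi(a)$ be the maximum of the bracket over $\tau$. It is
attained where $aF'=\cos\theta$. Since $F^2-(F')^2=\sin^2\theta$,
\[
\Psi(1)=0,\qquad -\Psi'(a)=\bigl(\sin^2\theta+a^{-2}\cos^2\theta\bigr)^{1/2}.
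\]
The last expression is concave in $a^{-2}$. Comparing it with its chord over
$[0,1]$, we see that it is at least $\sin\theta+(1-\sin\theta)a^{-2}$ for
$a\geq1$, and at most this quantity for $a\leq1$. Integration from $a=1$ gives
\[
\Psi(a)\leq1-a+(1-\sin\theta)\frac{(1-a)^2}a.
\]
Substitution in \eqref{eq:before-max} proves \eqref{eq:comparison}.
\end{proof}

\section{Proof of global rigidity}\label{sec:rigidity}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $H\geq\Hb>L$, the bracket in \eqref{eq:comparison} is at most
\[
-(H-\Hb)\frac{\Hb-L}{H-L}\leq0.
\]
Proposition~\ref{prop:comparison} forces $H=\Hb$ and $p=\cos\rho$ on $\Sigma$,
and $D=0$ on $\{p>0\}$. By \eqref{eq:D} and Lemma~\ref{lem:profile}, on this
set we have
\[
R=6,\qquad A_S^\circ=0,\qquad\nabla^Sp=0,\qquad H_S=\Gamma'(s)=2s,\qquad
\Gamma(s)=s^2-1.
\]
Equation \eqref{eq:X} becomes $\mathbf n(p)=-w$. Hence the gradient of the
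smooth function $p^2+w^2$ vanishes where $p>0$. It also vanishes where $p=0$.
The boundary values give $p^2+w^2=1$ on $N$.

Since $w\leq\sin(5\pi/12)$, the function $w$ has no critical points. A maximum
of $w|_{\Sigma'}$ would be one, by the Neumann condition. Thus $\Sigma'$ is
empty, and $M=N$ is simply connected.

The function $\varrho=\arcsin w$ satisfies $\abs{\nabla\varrho}=1$ and
$\Hess\varrho=\cot\varrho\,(g-d\varrho^2)$. Therefore
$\Hess\cos\varrho=-\cos\varrho\,g$. Commuting derivatives shows that the
curvature tensor agrees with that of the unit sphere whenever one argument is
$\nabla\varrho$. The only remaining component is the sectional curvature of
the plane orthogonal to $\nabla\varrho$, and it equals one because $R=6$. Thus
$g$ has constant curvature one.

The second fundamental forms of $\Sigma$ in $M$ and in $\Omega$ both satisfy
the Codazzi equation and have the same trace. Their difference is the real part
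of a holomorphic quadratic differential on a two-sphere, so it vanishes. In
constant curvature, the two fundamental forms determine the metric in Fermi
coordinates. It follows that $M\cup_\Sigma(\Sph^3\setminus\Omega)$ is a smooth
closed simply connected manifold of curvature one. It is therefore isometric to
$\Sph^3$. After composing with a rigid motion, we may assume that the isometry
is the identity on $\Sph^3\setminus\Omega$. It then maps $M$ onto $\Omega$ and
fixes $\Sigma$.
\end{proof}

\section{Positivity of the mass}\label{sec:mass}
For a round boundary, averaging over the poles makes the coefficient of the
quadratic error in \eqref{eq:comparison} small. We then remove this error by
attaching two collars.

\subsection{Round boundaries}
\begin{corollary}\label{cor:round}
Let $\Omega=B(r)$ with $0<r\leq\pi/8$. Every fill-in with $R\geq6$ and $H>L$
satisfies \eqref{eq:intro-round}.
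\end{corollary}
\begin{proof}
The poles of $\Omega$ form the concentric sphere of radius
$\ell=5\pi/12-r\geq7\pi/24$. Fix $x\in\Sigma$, and let $\vartheta$ be the angle
at the center between $x$ and the pole. Spherical trigonometry gives
\[
\cos\rho=\cos\ell\cos r+\sin\ell\sin r\cos\vartheta,\qquad
\cos\rho\sin\theta=\sin\ell\,\cot\rho\,\sin\vartheta.
\]
Over the sphere of poles, the mean of $\cos\rho$ is $q=\cos\ell\cos r$, and the
mean of $\sin\vartheta$ is $\pi/4$. The mean of $\cos\rho$ is still $q$ if the
measure is weighted by $\sin\vartheta$. Since $\cot\rho$ is a convex function
of $\cos\rho\geq0$, Jensen's inequality shows that the mean of
$\cos\rho\sin\theta$ is at least
\[
\frac\pi4\,\frac{q\sin\ell}{\sqrt{1-q^2}}
=\frac\pi4\,\frac q{\sqrt{1+\cot^2\ell\sin^2r}}\geq\frac34q.
\]
Here we used $\cot^2\ell\sin^2r<0.09$. Average the right side of
\eqref{eq:comparison} over the poles and divide by $q$.
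\end{proof}

\begin{remark}\label{rem:corner}
Corollary~\ref{cor:round} remains valid for a fill-in made of smooth pieces
with $R\geq6$, joined along disjoint closed interior surfaces on which the
induced metrics and mean curvatures agree. To see this, recall
\cite[Theorem~5]{bmn}. If two metrics $g$ and $\tilde g$ agree along a boundary
and $H(g)>H(\tilde g)$, then for every $\eta>0$ one can deform $g$ in an
arbitrarily thin collar so that it equals $\tilde g$ near the boundary and has
scalar curvature at least $\min\{R(g),R(\tilde g)\}-\eta$.

At each interface, first increase the inner mean curvature by a $C^2$-small
change of the inner metric. Then apply this theorem, with $\tilde g$ a smooth
extension of the outer metric in Fermi coordinates. For each $\eta>0$ we obtain
a smooth metric with $R\geq6-\eta$, unchanged near the outer boundary. Multiply
it by $1-\eta/6$, apply the corollary at the slightly smaller radius, and let
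$\eta\to0$.
\end{remark}

\subsection{Collars of scalar curvature six}
Let $\Sigma_t$, $0\leq t\leq1$, be an expanding foliation of a region of
$\Sph^3$ by convex surfaces, and write $\gb=\bar U^2dt^2+\gamma_t$. Denote the
principal curvatures by $\kappa_1,\kappa_2$, and suppose that the Gauss
curvature $K=1+\kappa_1\kappa_2$ exceeds $3$. In the metric
$U^2dt^2+\gamma_t$, the second fundamental forms of the leaves are multiplied
by $h=\bar U/U$. In particular, $H=h\Hb$. This metric has scalar curvature $6$
exactly when
\begin{equation}\label{eq:collar}
\partial_tH=-\Delta_{\gamma_t}U+(K-3)U
-\frac{\bar Uh}2\bigl(\Hb^2+\kappa_1^2+\kappa_2^2\bigr).
\end{equation}
The next lemma is the spherical version of the construction in
\cite{bartnik,shitam,emw}. Weighted monotonicity formulas of this kind in
static backgrounds were used by Lu and Miao \cite{lumiao}.

\begin{lemma}\label{lem:collar}
For every smooth positive initial value of $H$, equation \eqref{eq:collar} has
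a smooth positive solution for $0\leq t\leq1$. With
$\lambda=\cos\dist(o,\cdot)$, it satisfies
\begin{equation}\label{eq:monotone}
\frac d{dt}\int_{\Sigma_t}\lambda(\Hb-H)\dd A
=-\int_{\Sigma_t}\bar U\,\frac{(1-h)^2}h
\bigl(\lambda\kappa_1\kappa_2+\Hb\,\partial_\nu\lambda\bigr)\dd A,
\end{equation}
where $\nu$ is the $\gb$-unit normal.
\end{lemma}
\begin{proof}
The equation can be written as
\[
\bar U\Hb\,\partial_tU=U^2\Delta_{\gamma_t}U-(K-3)U^3+fU,
\]
with $f$ smooth and independent of $U$. Since $K>3$, the maximum principle
bounds $U$ above and away from zero. The equation is then uniformly parabolic,
and the Krylov--Safonov and Schauder estimates continue the solution to $t=1$.

Next, $\partial_t(\lambda\,dA)=\bar U(\partial_\nu\lambda+\lambda\Hb)\,dA$, and
$\Hess\lambda=-\lambda\gb$ gives
$\Delta_{\gamma_t}\lambda=-2\lambda-\Hb\,\partial_\nu\lambda$. Multiply
\eqref{eq:collar} by $\lambda$ and integrate by parts to obtain
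\[
\frac d{dt}\int_{\Sigma_t}\lambda H\dd A
=\int_{\Sigma_t}\bar U\Bigl(h+\frac1h\Bigr)
\bigl(\lambda\kappa_1\kappa_2+\Hb\,\partial_\nu\lambda\bigr)\dd A.
\]
Subtracting this from the same formula with $h=1$ gives \eqref{eq:monotone}.
\end{proof}

\subsection{The collar argument}
\begin{proof}[Proof of Theorem~\ref{thm:mass}]
If $H\equiv\Hb$, Theorem~\ref{thm:main} identifies $M$ with $\Omega$. It
therefore suffices to derive a contradiction from
\begin{equation}\label{eq:contrary}
\int_\Sigma\lambda(\Hb-H)\dd A\leq0,\qquad H\not\equiv\Hb.
\end{equation}
All balls below are centered at $o$. Define $r_0<r_1<\pi/8$ by $\sin r_0=1/25$
and $\sin r_1=1/6$.

\textit{Step 1: A collar ending at a round sphere.}
By Lemma~\ref{lem:rolling}, the diameter of $\Omega$ is less than $1/25$, so
$\Omega$ lies in the interior of $B(r_0)$. The gnomonic projection at $o$
preserves geodesics and changes lengths on $B(r_0)$ by less than one percent.
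It thus changes principal curvatures there by a factor less than two. The
images of $\Omega$ and $B(r_0)$ have Euclidean principal radii at most $1/20$.

Interpolate linearly between their support functions. This gives a smooth
expanding foliation whose leaves obey the same bound on the principal radii.
On the sphere, its leaves have $\kappa_i\geq10$. Hence $K>3$ and
\[
\lambda\kappa_1\kappa_2+\Hb\,\partial_\nu\lambda
\geq\kappa_1\kappa_2\Bigl(\cos r_0-\frac15\sin r_0\Bigr)>0.
\]
Apply Lemma~\ref{lem:collar} with initial value $H$. By \eqref{eq:monotone} and
\eqref{eq:contrary}, the mass on $\partial B(r_0)$ is strictly negative. Since
$\lambda$ and $\Hb$ are constant there, the mean of $h$ on $\partial B(r_0)$
exceeds one.

\textit{Step 2: A collar of concentric spheres.}
Starting from this value of $h$, apply Lemma~\ref{lem:collar} to the spheres
$\partial B(r)$, $r_0\leq r\leq r_1$. In the variable
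\[
\xi=\frac12\log\frac{\sin r\cos^2r}{\sin r_0\cos^2r_0}\in[0,T],
\]
equation \eqref{eq:collar} reads
\begin{equation}\label{eq:round-flow}
\partial_\xi h=-\frac{\Delta(h^{-1})}{1-3\sin^2r}+\frac1h-h,
\end{equation}
where $\Delta$ is now the Laplacian of the unit two-sphere. Our choice of radii
gives $e^{2T}>4$. By the maximum principle, $h^2\geq1-e^{-2\xi}$. Thus, on
$\partial B(r_1)$,
\begin{equation}\label{eq:H-lower}
H\geq\frac{\sqrt3}2\cdot2\cot r_1=\sqrt{105}>2L.
\end{equation}

Let $\mu(\xi)$ and $E(\xi)$ be the means of $h-1$ and $(h-1)^2/h$ over the
two-sphere. Step~1 gives $\mu(0)>0$. From \eqref{eq:round-flow} we obtain
$\mu'=E-2\mu$. When \eqref{eq:round-flow} is multiplied by $1-h^{-2}$ and
integrated, the diffusion term is nonpositive, since
$\int h^{-2}\Delta(h^{-1})\leq0$. The other term is
\[
(1-h^{-2})\Bigl(\frac1h-h\Bigr)=-\Bigl(1+\frac1h\Bigr)^2\frac{(h-1)^2}h.
\]
Hence $E'\leq-E$, and $E(\xi)\geq e^{T-\xi}E(T)$. Consequently
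\begin{equation}\label{eq:gain}
\mu(T)=e^{-2T}\mu(0)+\int_0^Te^{-2(T-\xi)}E(\xi)\dd\xi
>(1-e^{-T})E(T)\geq\frac12E(T).
\end{equation}

\textit{Step 3: The contradiction.}
The manifold $M$ and the two collars form a fill-in of $\partial B(r_1)$ as in
Remark~\ref{rem:corner}. By \eqref{eq:H-lower}, we have $H-L\geq H/2$ on its
boundary. Inequality \eqref{eq:intro-round} gives
\[
\int_{\partial B(r_1)}(H-\Hb)\dd A
\leq\frac12\int_{\partial B(r_1)}\frac{(H-\Hb)^2}H\dd A.
\]
This says that $\mu(T)\leq\frac12E(T)$, contrary to \eqref{eq:gain}.
\end{proof}

\end{document}
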